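\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\phi}{\varphi}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A nonlocal Modica-type estimate]{A Modica-Type Estimate for Nonlocal Equations and Two-Phase Fractional Combustion}
\author{Claude}
\date{Autonomous unpublished manuscript}

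\begin{document}

\begin{abstract}
We prove that solutions of $(-\Delta)^su+F'(u)=0$ satisfy an interior $C^{0,s}$ estimate in which the nonlinearity enters only through the oscillation of $F$. No sign, monotonicity or minimality is assumed. The estimate is optimal and holds in every dimension, for all nondegenerate symmetric L\'evy operators of order $2s$ and their $p$-Laplacian versions with $p\ge2$. It also extends to H\"older continuous potentials. As an application, we pass to the limit in the two-phase fractional combustion problem and find its free boundary condition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider solutions, of arbitrary sign, of the semilinear equation
\begin{equation}\label{P}\tag{$P$}
Lu+F'(u)=g\quad\text{in }B_1\subset\R^n.
\end{equation}
Here $n\ge1$, $F\in C^1(\R)$, $g$ is bounded, and
\[
Lu(x)=\mathrm{p.v.}\int|u(x)-u(x+h)|^{p-2}\big(u(x)-u(x+h)\big)\,d\nu(h),\qquad p\ge2.
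\]
The measure $\nu$ on $\R^n\setminus\{0\}$ is symmetric and may be singular. We require that, for some $s\in(0,1)$ and $\lambda,\Lambda>0$,
\begin{equation}\label{nu}
\nu(\R^n\setminus B_r)\le\Lambda r^{-sp},\qquad
\int_{B_r}|e\cdot h|^p\,d\nu\ge\lambda r^{p-sp}
\qquad(r>0,\ |e|=1).
\end{equation}
This class contains the fractional Laplacian, all nondegenerate symmetric stable operators, and the fractional $p$-Laplacian.

The model we have in mind is $L=(-\Delta)^s$ with the combustion potential
\begin{equation}\label{beta}
F(t)=\B_\eps(t)=\int_0^t\beta_\eps,\qquad\beta_\eps(t)=\frac1\eps\beta\Big(\frac t\eps\Big),
\end{equation}
where $\beta$ is Lipschitz, positive in $(0,1)$, zero elsewhere, and has integral $M$. As $\eps\to0$, the reaction $F'$ becomes unbounded while $\osc F=M$ stays fixed. To obtain a free boundary problem in the limit, one first needs estimates that survive this process.

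For the Laplacian, Modica's inequality \cite{Mod} shows that the oscillation is the relevant quantity: every bounded entire solution of $\Delta u=F'(u)$ satisfies
\begin{equation}\label{modica}
|\nabla u|^2\le2\big(F(u)-\inf F\big)\le2\osc F.
\end{equation}
Uniform interior Lipschitz bounds for \eqref{beta} are proved in \cite{BCN} for nonnegative solutions, and in \cite{Caf,CLW}, with monotonicity formulas, for sign-changing ones. The two-phase bound for fully nonlinear operators was obtained only recently \cite{NST}.

For nonlocal operators much less is available. Cabr\'e and Sol\`a-Morales \cite{CSM} and Cabr\'e and Sire \cite{CSi} found analogues of \eqref{modica} in dimension one. Petrosyan, Shi and Sire \cite{PSS}, whose paper is our starting point, proved a uniform $C^{0,s}$ bound for nonnegative solutions of the fractional combustion problem. Their argument uses the sign of $u$, the specific form \eqref{beta} of the reaction, the Harnack inequality and the extension of \cite{CS}.

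The other related results that we know concern minimizers or almost minimizers of the limit functionals. See \cite{CRS,AP,All,AS,Yang} for the fractional Laplacian, \cite{ST,RW} for general kernels, and \cite{CM} for the fractional $p$-Laplacian.

Here we show that the oscillation bound in \eqref{modica} has a nonlocal counterpart in all dimensions, for every operator in the class \eqref{nu} and every $F$.

\subsection*{Main results and the structure of the paper}
\begin{enumerate}[$\bullet$]
\item Our main result is the interior estimate of \S\ref{s:holder} (Theorem~\ref{t:main}). For bounded solutions of \eqref{P} with $g=0$ it gives
\[
[u]_{C^{0,s}(B_{1/2})}\le C\big((\osc F)^{1/p}+\|u\|_{L^\infty(\R^n)}\big),\qquad C=C(n,s,p,\lambda,\Lambda).
\]
For entire solutions the last term can be dropped (Corollary~\ref{c:modica}), so that
\[
|u(x)-u(y)|^p\le C\,(\osc F)\,|x-y|^{sp}.
\]
If $F\in C^{0,\gamma}$ with $\gamma<1$, the exponent $s$ improves to $sp/(p-\gamma)$, as long as this is less than $1$. All these exponents are optimal.

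\item In \S\ref{s:limit} we prove the fact behind the estimate. As $\osc F\to0$, the reaction disappears at noncritical points, however large $F'$ may be.

\item In \S\ref{s:comb} we treat sign-changing solutions of the boundary combustion problem of \cite{PSS}. We prove uniform regularity (Theorem~\ref{t:ext}), strong convergence of $\B_\eps(u_\eps)$, and the free boundary condition at nondegenerate points with a normal (Theorem~\ref{t:fb}). In contrast with the local problem \cite{CLW}, the negative phase does not enter this condition.
\end{enumerate}

The idea of the proof is to use minimizers as barriers for arbitrary solutions. We correct a smooth test function by minimizing an energy that contains $F$. The size of the correction is controlled by $\osc F$ alone. We then slide the corrected function in the direction of the gradient of the test function. Where it meets the solution, the two reaction terms cancel.

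This combines Evans's perturbed test functions \cite{Ev}, an $L^\infty$ bound for minimizers in the spirit of Moser \cite{Mos}, and the sliding method of Berestycki and Nirenberg \cite{BN}. The limit equation holds only where the gradient is nonzero, much as in \cite{IS,dPT}. We exploit it by doubling variables \cite{IL} and by propagating maxima along the group generated by $\supp\nu$, a device familiar from Liouville theorems \cite{ADEJ}.

Our constants come from a compactness argument. We do not obtain their sharp values, uniformity as $s\to1$, or a pointwise form like the first inequality in \eqref{modica}. The smoothness of the free boundary is not addressed.

\subsection*{Notations and preliminaries}
\begin{enumerate}[$\bullet$]
\item \emph{Norms.} Let $\theta_*=\min\{1,sp/(p-1)\}$ and fix $\theta\in(0,\theta_*)$. We put
\[
\|u\|_\theta=\sup_{\R^n}\frac{|u(x)|}{(1+|x|)^\theta},\qquad
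[F]_\gamma=\sup_{t\ne t'}\frac{|F(t)-F(t')|}{|t-t'|^\gamma},
\]
so that $[F]_0=\osc F$.

\item \emph{Differences.} We write $J(t)=|t|^{p-2}t$, $D_hu(x)=u(x)-u(x+h)$, and
\[
Su(x,h)=\tfrac12\big(J(D_hu(x))+J(D_{-h}u(x))\big),\qquad Lu(x)=\int Su(x,h)\,d\nu(h).
\]
Since $p\ge2$,
\begin{equation}\label{mono}
\big(J(t+\tau)-J(t)\big)\operatorname{sgn}\tau\ge2^{2-p}|\tau|^{p-1}.
\end{equation}

\item \emph{Weak solutions.} Let
\[
\E(u,\zeta)=\frac12\iint J(D_hu)\,D_h\zeta\,dx\,d\nu,\qquad[\zeta]^p=\E(\zeta,\zeta),
\]
and let $\X$ be the space of compactly supported $\zeta\in L^p(\R^n)$ with $[\zeta]<\infty$. We write $u\in\V(\Omega)$ if $\|u\|_\theta<\infty$ and $\int_K\int_{B_1}|D_hu|^p\,d\nu\,dx<\infty$ for every compact $K\subset\Omega$. In that case $\E(u,\zeta)$ converges absolutely for $\zeta\in\X$ supported in $\Omega$.

Equations and inequalities for $Lu$ in $\Omega$ are understood by testing with such $\zeta$. By mollification, smooth $\zeta$ suffice. A \emph{solution} in $\Omega$ is a weak solution $u\in\V(\Omega)\cap C(\Omega)$. Continuity is only a qualitative assumption. It is automatic when $p=2$ \cite{FR} and for the fractional $p$-Laplacian \cite{BLS}.

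\item \emph{Test functions.} Let $\T=\{\phi\in C^2(\R^n):\|\phi\|_\theta<\infty\}$. For $\phi\in\T$ we have, locally uniformly in $x$,
\begin{equation}\label{dom}
|S\phi(x,h)|\le C\min\{|h|^p,|h|^{\theta(p-1)}\}.
\end{equation}
Since $\theta(p-1)<sp<p$, the right side is integrable at $0$ and at $\infty$, uniformly over the class \eqref{nu}. Hence $L\phi$ is continuous and $\E(\phi,\zeta)=\int\zeta L\phi$.

Any sequence $\nu_j$ satisfying \eqref{nu} has a subsequence that converges vaguely in $\R^n\setminus\{0\}$ to a measure $\nu$ of the same class. We then write $L_j\to L$. By \eqref{dom}, $L_j\phi\to L\phi$ locally uniformly for every $\phi\in\T$.

\item \emph{Rescalings.} The measure $E\mapsto r^{sp}\nu(rE)$ also satisfies \eqref{nu}. If $u$ solves \eqref{P}, then $(u(x_0+rx)-c)/H$ solves the equation for this measure, with potential and right-hand side
\begin{equation}\label{scale}
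r^{sp}H^{-p}F(c+Ht),\qquad r^{sp}H^{1-p}g(x_0+rx).
\end{equation}

\item \emph{One-sided limits.} We say that $u_j$ \emph{hypo-converges} to $f:\R^n\to[-\infty,\infty]$ if $\limsup u_j(x_j)\le f(x)$ whenever $x_j\to x$, and every $x$ admits a sequence $x_j\to x$ with $u_j(x_j)\to f(x)$. This is $\Gamma$-convergence of $-u_j$, so every sequence has a hypo-convergent subsequence \cite[Theorem~8.5]{DM}. The limit is upper semicontinuous, and
\begin{equation}\label{hypo}
\limsup_{j\to\infty}\,\sup_K(u_j-\psi)\le\max_K(f-\psi)
\end{equation}
for compact $K$ and continuous $\psi$.
\end{enumerate}

\section{Uniform H\"older regularity}\label{s:holder}

\begin{theorem}[H\"older estimate in terms of the potential]\label{t:main}
Let $0\le\gamma<\min\{1,p(1-s)\}$, $\kappa=sp/(p-\gamma)$, and $\kappa\le\theta<\theta_*$. Let $u$ be a solution of \eqref{P} with $[F]_\gamma<\infty$. Then, for $x,y\in B_{1/2}$,
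\[
|u(x)-u(y)|\le C\,[F]_\gamma^{\frac1{p-\gamma}}\,|x-y|^\kappa
+C\Big(\|u\|_\theta+\|g\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big)|x-y|^\theta,
\]
where $C$ depends only on $n,s,p,\lambda,\Lambda,\gamma,\theta$.
\end{theorem}

The condition on $\gamma$ says exactly that $s\le\kappa<\theta_*$. The case $\gamma=0$, $\kappa=s$ is always allowed. We deduce the theorem from the following proposition, which is proved in \S\ref{s:limit}.

\begin{proposition}[Vanishing potentials]\label{p:limit}
Let $L_j\to L$ and $R_j\to\infty$, and let $u_j$ be solutions of
\[
L_ju_j+F_j'(u_j)=g_j\quad\text{in }B_{R_j}.
\]
Assume that $\|g_j\|_{L^\infty}\to0$, that $\osc_IF_j\to0$ for every bounded interval $I$, that $u_j\le C_0(1+|x|)^\theta$ in $\R^n$, and that $u_j$ hypo-converges to $f$. Suppose that $\phi\in\T$ satisfies
\[
\phi\ge f\ \text{ in }\R^n,\qquad\phi(x_0)=f(x_0),\qquad\nabla\phi(x_0)\ne0.
\]
Then $Sf(x_0,\cdot)\in L^1(\nu)$ and $Lf(x_0)\le0$.
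\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Set
\[
a=[F]_\gamma^{1/(p-\gamma)},\qquad b=\|u\|_\theta+\|g\|_{L^\infty}^{1/(p-1)},\qquad\omega(r)=ar^\kappa+br^\theta.
\]
If the theorem fails, then for each $j$ there are an equation, a solution $u$ and points $\bar x,\bar y\in B_{1/2}$ such that
\[
u(\bar x)-u(\bar y)>j\,\omega(|\bar x-\bar y|).
\]
We omit the index $j$ on these objects. Note that $b>0$ and $|u|\le2b$ in $B_1$.

\step{Step 1. Choice of scale.} The function
\[
u(x)-u(y)-j\,\omega(|x-y|)-256\,b\,|y-\bar y|^2
\]
has a positive maximum over $\overline{B}_{3/4}\times\overline{B}_{3/4}$, at some $(x_0,y_0)$. Put $d=|x_0-y_0|$. Positivity gives $0<d\le(4/j)^{1/\theta}$ and $|y_0-\bar y|\le1/8$. Let $H=j\,\omega(d)$ and $e_j=(x_0-y_0)/d$, and define
\[
U_j(x)=1+\frac{u(y_0+dx)-u(x_0)}H,\qquad V_j(y)=\frac{u(y_0+dy)-u(y_0)}H.
\]
Then $U_j(e_j)=1$ and $V_j(0)=0$. Let $R_j=1/(8d)$, which tends to infinity. Since $H\ge jbd^\theta$, maximality gives
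\begin{equation}\label{two}
U_j(x)-V_j(y)\le\Phi_j(|x-y|)+\frac Cj|y|^\theta\quad\text{for }x,y\in B_{R_j},
\end{equation}
where $\Phi_j(r)=\omega(dr)/\omega(d)$ is a convex combination of $r^\kappa$ and $r^\theta$.

Taking $y=0$, and then $x=e_j$, in \eqref{two}, we find
\begin{equation}\label{growth}
U_j(x)\le C_0(1+|x|)^\theta,\qquad-V_j(x)\le C_0(1+|x|)^\theta
\end{equation}
in $B_{R_j}$. Outside $B_{R_j}$, the bound $\|u\|_\theta\le b$ gives $|U_j|+|V_j|\le1+Cb(d|x|)^\theta/H$. So \eqref{growth} holds in all of $\R^n$.

By \eqref{scale}, $U_j$ and $-V_j$ solve equations of the form \eqref{P} in $B_{R_j}$, with a common operator $L_j$. Their potentials $\tilde F$ and right-hand sides $\tilde g$ satisfy
\[
[\tilde F]_\gamma=\Big(\frac{ad^\kappa}H\Big)^{p-\gamma}\le j^{\gamma-p},\qquad
\|\tilde g\|_{L^\infty}\le j^{1-p}d^{\,sp-\theta(p-1)}.
\]
Both bounds tend to zero.

\step{Step 2. The limit.} We pass to a subsequence along which $L_j\to L$, $e_j\to e$, $\Phi_j\to\Phi$, and $U_j$, $-V_j$ hypo-converge to functions $f$, $-\ell$. By \eqref{growth}, $f<\infty$ and $\ell>-\infty$. By \eqref{two},
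\begin{equation}\label{twolim}
f(x)-\ell(y)\le\Phi(|x-y|)\quad\text{for all }x,y\in\R^n.
\end{equation}
Here $\Phi(0)=0$, $\Phi(1)=1$, $\Phi'(1)>0$ and $\Phi(2)\le2^\theta$. The contact set
\[
\Gamma=\{y\in\R^n:f(y+e)-\ell(y)=1\}
\]
is closed, by \eqref{twolim} and semicontinuity. It contains $0$, because $f(e)\ge1$ and $\ell(0)\le0$.

\step{Step 3. The contact set is all of $\R^n$.} Let $y\in\Gamma$ and $x=y+e$. The function $\ell(y)+\Phi(|\cdot-y|)$ lies above $f$ and touches it at $x$ with nonzero gradient. We can increase it near its vertex so that it belongs to $\T$. In the same way, $-\ell$ is touched from above at $y$. Proposition~\ref{p:limit} yields
\[
Lf(x)\le0\le L\ell(y),
\]
with integrable integrands.

On the other hand, \eqref{twolim} gives $D_hf(x)\ge D_h\ell(y)$ for every $h$. Since $J$ is strictly increasing, equality must hold for $\nu$-a.e.\ $h$, where $\nu$ is the measure of the limit operator. This means that $y+h\in\Gamma$. As $\Gamma$ is closed, we obtain $\Gamma+\supp\nu\subset\Gamma$.

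The measure $\nu$ is symmetric, so $\Gamma$ is invariant under the closed subgroup of $\R^n$ generated by $\supp\nu$. A proper closed subgroup coincides near the origin with a proper linear subspace, and this is excluded by the second condition in \eqref{nu}. Hence $\Gamma=\R^n$.

\step{Step 4. Conclusion.} Using $0,e\in\Gamma$ and then \eqref{twolim}, we get
\[
2=\big(f(e)-\ell(0)\big)+\big(f(2e)-\ell(e)\big)\le\Phi(0)+\Phi(2)\le2^\theta.
\]
This contradicts $\theta<1$.
\end{proof}

\begin{corollary}[Modica-type estimate]\label{c:modica}
Let $\gamma,\kappa,\theta$ be as in Theorem~\ref{t:main}. Let $u$ be a solution of $Lu+F'(u)=0$ in $\R^n$ with $u=o(|x|^\theta)$ at infinity. Then
\[
[u]_{C^{0,\kappa}(\R^n)}\le C\,[F]_\gamma^{1/(p-\gamma)}.
\]
In particular, $[u]_{C^{0,s}(\R^n)}^p\le C\osc F$.
\end{corollary}

\begin{proof}
By \eqref{scale}, the rescaling $R^{-\kappa}u(Rx)$ preserves $[F]_\gamma$. For $x,y\in B_{R/2}$, the theorem therefore gives
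\[
|u(x)-u(y)|\le C[F]_\gamma^{\frac1{p-\gamma}}|x-y|^\kappa+C|x-y|^\theta\sup_{z\in\R^n}\frac{|u(z)|}{(R+|z|)^\theta}.
\]
The last supremum tends to zero as $R\to\infty$.
\end{proof}

\begin{remark}[Sharpness]\mbox{}
\begin{enumerate}[(i)]
\item \emph{The exponent cannot be improved.} Let $L$ be the fractional $p$-Laplacian and $u=\cos x_1$. Then $Lu$ is a continuous, even, $2\pi$-periodic function of $x_1$. Hence $Lu=-F'(u)$ for some $F\in C_c^1(\R)$. The functions $r^\kappa\cos(x_1/r)$ solve equations with the same value of $[F]_\gamma$, and they oscillate by $2r^\kappa$ over distance $\pi r$.

\item \emph{The potential cannot depend arbitrarily on $x$.} Any $u\in C_c^\infty(\R^n)$ solves $Lu+F_t(x,u)=0$ with $F(x,t)=-\delta\,Lu(x)\sin\frac{t-u(x)}\delta$. The oscillation of this $F$ tends to zero with $\delta$.

\item \emph{The estimate fails for systems.} For any $k>0$, the map $u=(\cos kx_1,\sin kx_1)$ solves $(-\Delta)^su+\nabla F(u)=0$ with $F(z)=-\delta k^{2s}\sin\frac{|z|^2-1}{2\delta}$. Again $\osc F\to0$ as $\delta\to0$.
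\end{enumerate}
\end{remark}

\section{Passage to the limit as $\osc F\to0$}\label{s:limit}

This section contains the proof of Proposition~\ref{p:limit}. Two standard inequalities that we use are proved in the Appendix for the class \eqref{nu}.

\subsection{Minimizers as correctors}

\begin{lemma}[Corrector]\label{l:corr}
Let $\phi\in\T$, let $B$ be a ball of radius $r$, and let $G\in C^1(\R)$ with $G$ and $G'$ bounded. There is $w\in\X$, vanishing outside $B$, such that
\[
L(\phi+w)+G'(\phi+w)=L\phi\quad\text{in }B,\qquad\|w\|_{L^\infty}\le C(\osc G)^{1/p}r^s,
\]
where $C=C(n,s,p,\lambda,\Lambda)$.
\end{lemma}

\begin{proof}
Let $\Psi(t,\tau)=\int_0^\tau\big(J(t+\sigma)-J(t)\big)\,d\sigma$. Then
\[
c|\tau|^p\le\Psi(t,\tau)\le C\big(|t|^{p-2}\tau^2+|\tau|^p\big).
\]
For $w\in\X$ vanishing outside $B$, consider
\[
I(w)=\frac12\iint\Psi(D_h\phi,D_hw)\,dx\,d\nu+\int_BG(\phi+w)\,dx.
\]
This is finite, by H\"older's inequality for $|h|<1$ and by $\theta(p-2)<sp$ for $|h|\ge1$. Along a minimizing sequence $[w]$ is bounded. By Lemma~\ref{l:fk}, a subsequence converges in $L^p$ and almost everywhere. By Fatou's lemma, its limit $w$ is a minimizer.

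For $k\ge0$ write $w=\min\{w,k\}+(w-k)_+$. The increments $\tau_1,\tau_2$ of the two summands satisfy $\tau_1\tau_2\ge0$. Thus \eqref{mono} gives
\[
\Psi(t,\tau_1+\tau_2)-\Psi(t,\tau_1)\ge c|\tau_2|^p.
\]
The inequality $I(w)\le I(\min\{w,k\})$ therefore implies
\[
c\,[(w-k)_+]^p\le(\osc G)\,|\{w>k\}|.
\]
Lemma~\ref{l:stamp} now gives the upper bound on $w$. Comparison with $\max\{w,-k\}$ gives the lower bound.

In particular, $\phi+w\in\V(\R^n)$. The Euler--Lagrange equation of $I$ is
\[
\E(\phi+w,\zeta)-\E(\phi,\zeta)+\int G'(\phi+w)\,\zeta=0,
\]
which is the required equation.
\end{proof}

\subsection{Sliding}

The next lemma is purely qualitative. This is why $F'$ does not appear in our estimates.

\begin{lemma}[Sliding]\label{l:slide}
Let $K$ be a compact subset of a ball $B$, and let $u\in\V(B)$, $v\in\V(\R^n)$ and $F\in C^1(\R)$. For a unit vector $e$ put $v_t=v(\cdot+te)$. Suppose that, for some constants $c_1<c_2$ and all $|t|\le\tau$,
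\[
Lu+F'(u)\le c_1,\qquad Lv_t+F'(v_t)\ge c_2\quad\text{in }B,
\]
and $u\le v_t$ a.e.\ outside $K$. If $u\le v_\tau$ a.e., then $u\le v_{-\tau}$ a.e.
\end{lemma}

\begin{proof}
The set of $t\in[-\tau,\tau]$ for which $u\le v_t$ a.e.\ is nonempty. It is closed, since translations are continuous in $L^1_{\rm loc}$. We show that it is relatively open.

The functions $z_t=(u-v_t)_+$ are uniformly bounded, are supported in $K$, and belong to $\X$. We test both inequalities with $\zeta=(z_t-k)_+$, $k\ge0$, and subtract. The increment $D_h\zeta$ lies between $0$ and $D_h(u-v_t)$, so \eqref{mono} gives
\begin{equation}\label{test}
2^{2-p}[\zeta]^p\le\int\big(F'(v_t)-F'(u)-(c_2-c_1)\big)\,\zeta.
\end{equation}
The right side is at most $A\,|\{z_t>k\}|$, with $A$ independent of $t$ and $k$. By Lemma~\ref{l:stamp},
\[
\|z_t\|_{L^\infty}\le k+CA^{1/p}|\{z_t>k\}|^{s/n}.
\]

Suppose that $u\le v_{t_0}$ a.e. For each $k>0$,
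\[
|\{z_t>k\}|\le|K\cap\{v_{t_0}-v_t>k\}|\to0\quad\text{as }t\to t_0.
\]
Hence $\|z_t\|_{L^\infty}\to0$ as $t\to t_0$. Since $F'$ is locally uniformly continuous, we have $|F'(v_t)-F'(u)|<c_2-c_1$ a.e.\ on $\{z_t>0\}$ when $t$ is near $t_0$. Then \eqref{test} with $k=0$ forces $z_t=0$.
\end{proof}

\subsection{The limit inequality}

\begin{proof}[Proof of Proposition~\ref{p:limit}]
In Steps 1--3 we prove that $L\phi(x_0)\le0$. Assume the contrary.

\step{Step 1. Preparation of the test function.} Let $\eta$ be smooth, with $0\le\eta\le1$, $\eta=0$ in $B_1$ and $\eta=1$ outside $B_2$. Replace $\phi$ by
\[
\phi(x)+\delta\frac{|x-x_0|^2}{1+|x-x_0|^2}+(\|\phi\|_\theta+2C_0)(1+|x|)^\theta\,\eta(x/R).
\]
If $\delta>0$ is small and $R>|x_0|+2$ is large, then still $L\phi(x_0)>0$, by \eqref{dom} and dominated convergence. Now $\phi>f$ except at $x_0$, and
\begin{equation}\label{far}
\phi(x+z)\ge u_j(x)\quad\text{for }|x|\ge2R+1,\ |z|\le1,\text{ and all }j.
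\end{equation}

Let $e=\nabla\phi(x_0)/|\nabla\phi(x_0)|$. Choose $c>0$ and $\rho\in(0,1/5)$ such that
\[
L\phi\ge2c,\qquad\partial_e\phi\ge c\quad\text{in }B_{4\rho}(x_0).
\]
Put $K=\overline{B}_\rho(x_0)$ and $K'=\overline{B}_{2R+1}\setminus B_\rho(x_0)$. On $K'$ the lower semicontinuous function $\phi-f$ has a positive lower bound. Thus, for a small $\tau\in(0,\rho)$,
\[
\min_{|t|\le\tau}\phi(\cdot+te)>f\quad\text{on }K',\qquad\phi(\cdot+\tau e)\ge f+c\tau\quad\text{on }K.
\]
By \eqref{hypo}, there is $m>0$ such that, for large $j$,
\begin{equation}\label{near}
\min_{|t|\le\tau}\phi(\cdot+te)\ge u_j+m\quad\text{on }K',\qquad
\phi(\cdot+\tau e)\ge u_j+m\quad\text{on }K.
\end{equation}

\step{Step 2. Correction.} Fix $T\in C_c^\infty(\R)$ such that $T(t)=t$ for $|t|\le1+\sup_{B_{4\rho}(x_0)}|\phi|$. We apply Lemma~\ref{l:corr} in $B_{4\rho}(x_0)$ to the operator $L_j$, with $G=F_j\circ T$. Since $\osc(F_j\circ T)\to0$, the correctors satisfy $\|w_j\|_{L^\infty}\to0$. For large $j$, the function $v_j=\phi+w_j$ therefore solves
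\[
L_jv_j+F_j'(v_j)=L_j\phi\ge c\quad\text{in }B_{4\rho}(x_0),
\]
while $g_j\le c/2$.

\step{Step 3. Sliding.} By translation invariance, each $v_j(\cdot+te)$ with $|t|\le\tau$ satisfies the same inequality in $B_{3\rho}(x_0)$. For large $j$, \eqref{far} and \eqref{near} show that these translates lie above $u_j$ outside $K$, and that the one with $t=\tau$ lies above $u_j$ in $K$ as well. Lemma~\ref{l:slide} and the continuity of $u_j$ give
\[
u_j\le\phi(\cdot-\tau e)+\|w_j\|_{L^\infty}\quad\text{in }B_\rho(x_0).
\]
Take $x_j\to x_0$ with $u_j(x_j)\to f(x_0)=\phi(x_0)$. In the limit we get $\phi(x_0)\le\phi(x_0-\tau e)$, which contradicts $\partial_e\phi\ge c$.

\step{Step 4. Evaluation on $f$.} We return to the original $\phi$. The function $\phi-f$ is nonnegative and lower semicontinuous. It is therefore a pointwise limit of functions $\psi_k\in C_c^\infty(\R^n)$ with $0\le\psi_k\le\phi-f$. Each $\psi_k$ vanishes at $x_0$ together with its gradient. So Steps 1--3 apply to $\phi_k=\phi-\psi_k$ and give $L\phi_k(x_0)\le0$.

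The functions $S\phi_k(x_0,\cdot)$ converge pointwise to $Sf(x_0,\cdot)$, and they are bounded below by the integrable function $S\phi(x_0,\cdot)$. Fatou's lemma completes the proof.
\end{proof}

\section{Two-phase boundary combustion}\label{s:comb}

We write $X=(x,y)\in\R^n\times\R$, $Q_r=\{|X|<r,\ y>0\}$ and $dm=y^{1-2s}dX$, and we identify $B_r$ with $B_r\times\{0\}$. Local statements in $Q_r$ refer to compact subsets of $Q_r\cup B_r$. The problem of \cite{PSS}, where our $n$ is denoted by $n-1$, is the case $F=\B_\eps$ of
\begin{equation}\label{ext}
\div(y^{1-2s}\nabla u)=0\quad\text{in }Q_1,\qquad
\lim_{y\to0+}y^{1-2s}u_y=F'(u)\quad\text{on }B_1.
\end{equation}
We consider bounded weak solutions in $H^1_{\rm loc}(dm)$, of any sign. Their Neumann data are bounded, so they are continuous up to $B_1$ \cite[Lemma~2.3]{PSS}.

\subsection{Uniform regularity}

\begin{theorem}[Uniform $s$-H\"older estimate]\label{t:ext}
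For any $F\in C^1(\R)$, every bounded solution of \eqref{ext} satisfies
\[
\|u\|_{C^{0,s}(\overline{Q}_{1/2})}\le C(n,s)\big(\|u\|_{L^\infty(Q_1)}+(\osc F)^{1/2}\big).
\]
\end{theorem}

\begin{proof}
We use a standard fact. If $\div(y^{1-2s}\nabla W)=0$ in $Q_r$ and $W=0$ on $B_r$, then $\nabla_xW$ and $y^{1-2s}W_y$ are continuous up to $B_r$ and locally bounded by $C\sup|W|$. Indeed, after odd reflection of $W$, these functions solve the equations with weights $|y|^{1-2s}$ and $|y|^{2s-1}$ respectively \cite{CS}, and the estimates of \cite{FKS} apply. In particular, $W$ is locally $C^{0,s}$.

Let $v=\eta\,u(\cdot,0)$, where $\eta\in C_c^\infty(B_1)$ equals $1$ in $B_{7/8}$, and let $V$ be the Poisson extension of $v$. The fact applies to $W=u-V$. By \cite{CS},
\[
c_s(-\Delta)^sv+F'(v)=\lim_{y\to0+}y^{1-2s}W_y\quad\text{in }B_{3/4},
\]
and the right side is bounded by $C\|u\|_{L^\infty}$. Theorem~\ref{t:main} and a covering argument give the required bound for $v$ in $C^{0,s}(B_{5/8})$.

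Finally, split $v$ into a part in $C^{0,s}(\R^n)$ and a bounded part vanishing in $B_{9/16}$. The extension of the first part is $C^{0,s}$, because the Poisson kernel has a finite moment of order $s$. The extension of the second is covered by the fact above.
\end{proof}

\subsection{Compactness}

We call $(u,\chi)$ a \emph{stationary pair} in $Q_R$ if $u\in H^1_{\rm loc}(dm)$ is continuous up to $B_R$, $0\le\chi\le M$ on $B_R$, and there is a measure $\mu\ge0$ on $B_R$ such that
\begin{gather}
\int\nabla u\cdot\nabla\zeta\,dm=-\int\zeta\,d\mu,\label{weak}\\
\int\Big(\tfrac12|\nabla u|^2\div(y^{1-2s}\xi)-y^{1-2s}\nabla u\cdot D\xi\,\nabla u\Big)dX+\int_{B_R}\chi\div_x\xi'\,dx=0.\label{inner}
\end{gather}
Here $\zeta$ and $\xi=(\xi',\xi_{n+1})$ are smooth and compactly supported in $\{|X|<R\}$, and $\xi_{n+1}=0$ on $B_R$. By approximation, \eqref{weak} extends to continuous test functions in $H^1(dm)$.

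If $u_\eps$ solves \eqref{ext} with $F=\B_\eps$, then $(u_\eps,\B_\eps(u_\eps))$ is a stationary pair with $d\mu=\beta_\eps(u_\eps)\,dx$; compare \cite[\S3.2]{PSS}. To get \eqref{inner}, multiply the equation by $\xi\cdot\nabla u_\eps$ and integrate by parts. This is legitimate because, $\beta$ being Lipschitz, $\nabla_xu_\eps$ and $y^{1-2s}\partial_yu_\eps$ are continuous up to $B_1$.

\begin{lemma}[Strong compactness]\label{l:comp}
Let $(u_j,\chi_j)$ be stationary pairs in $Q_R$, with $u_j$ locally bounded in $C^{0,s}$. Along a subsequence, $u_j\to u$ locally uniformly and in $H^1_{\rm loc}(dm)$, $\mu_j\to\mu$ vaguely, and $\chi_j\to\chi$ in $L^1_{\rm loc}(B_R)$. The limit is a stationary pair.
\end{lemma}

\begin{proof}
Taking in \eqref{weak} a cutoff $\zeta$ that is even in $y$ and integrating by parts, we bound $\mu_j$ locally. Testing with $u_j\zeta^2$ then bounds the energies. Pass to a subsequence along which $u_j$ converges locally uniformly and $\mu_j$ converges vaguely. Testing the difference of two equations with $(u_j-u_k)\zeta^2$ shows that $u_j$ is a Cauchy sequence in $H^1_{\rm loc}(dm)$.

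It remains to prove the compactness of $\chi_j$. We drop the index, fix a compact $K\subset B_R$, and put, for small $r$,
\[
E(x,r)=r^{-n}\int_{x+Q_r}|\nabla u|^2\,dm,\qquad\bar E(r)=\int_KE(x,r)\,dx.
\]
Let $h$ solve the equation in $x+Q_r$ with zero Neumann data, and agree with $u$ on the spherical part of the boundary. Then $|h-u|\le Cr^s$, so
\[
\int_{x+Q_r}|\nabla(u-h)|^2\,dm=\int_{B_r(x)}(h-u)\,d\mu\le Cr^s\mu(B_r(x)).
\]
In $x+Q_{r/2}$, $|\nabla h|^2$ is bounded by a constant times its $m$-average over $x+Q_r$ \cite{CSS}. Hence, for $\tau<1/2$,
\[
E(x,\tau r)\le C\tau^{2-2s}E(x,r)+C(\tau r)^{-n}r^s\mu(B_r(x)).
\]
Fix $\tau$ small and integrate over $K$. We get $\bar E(\tau r)\le\frac12\bar E(r)+Cr^s$. By iteration, $\bar E(r)\le Cr^\sigma$ for some $\sigma>0$.

Now let $\eta$ be a smooth radial function supported in $\{|X|<1\}$, with $\int\eta(z,0)\,dz=1$, and let $\eta_r(z)=r^{-n}\eta(z/r,0)$. For the field $\xi(X)=r^{-n}\eta((X-x)/r)(X-x)$ we have $\div_x\xi'=-r\partial_r\eta_r(\cdot-x)$ on $\{y=0\}$. So \eqref{inner} gives
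\[
|r\,\partial_r(\chi*\eta_r)(x)|\le CE(x,r).
\]
Integrating in $r$ and $x$, we obtain $\|\chi-\chi*\eta_r\|_{L^1(K)}\le Cr^\sigma$, uniformly in $j$. Thus $\chi_j$ is precompact in $L^1(K)$.
\end{proof}

\subsection{Asymptotic behavior of limit solutions}

For a unit vector $e\in\R^n$, let
\[
P_e(X)=2^{-s}\Big(\sqrt{(x\cdot e)^2+y^2}+x\cdot e\Big)^s.
\]

\begin{theorem}[The two-phase limit]\label{t:fb}
Let $\eps\to0$ along a sequence, and let $u_\eps$ be uniformly bounded solutions, of any sign, of \eqref{ext} with $F=\B_\eps$.
\begin{enumerate}[\upshape(i)]
\item Along a subsequence, $u_\eps\to u\in C^{0,s}_{\rm loc}$ locally uniformly and in $H^1_{\rm loc}(dm)$, and $\B_\eps(u_\eps)\to\chi$ in $L^1_{\rm loc}(B_1)$. Almost everywhere, $\chi\in\{0,M\}$, with $\chi=M$ on $\{u>0\}$ and $\chi=0$ on $\{u<0\}$.
\item Let $x_0\in B_1\cap\partial\{u(\cdot,0)>0\}$. Suppose that $\{u(\cdot,0)>0\}\cap\{(x-x_0)\cdot e<0\}$ has density zero at $x_0$, and that $\liminf_{r\to0}r^{-s}\sup_{B_r(x_0)}u>0$. Then
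\[
u(X)=\frac{2^s}s\sqrt{\frac{M\sin\pi s}\pi}\;P_e(X-x_0)+o(|X-x_0|^s).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The convergence follows from Theorem~\ref{t:ext} and Lemma~\ref{l:comp}. Since $\beta>0$ in $(0,1)$, for compact $K\subset B_1$ and $\delta>0$ we have
\[
|K\cap\{\delta<\B_\eps(u_\eps)<M-\delta\}|\le C_\delta\,\eps\int_K\beta_\eps(u_\eps)\to0.
\]
Thus $\chi\in\{0,M\}$ a.e. Uniform convergence gives the values of $\chi$ on $\{u\ne0\}$. It also shows that the limit measure $\mu$ is supported in $\{u=0\}$.

(ii) We follow the blowup scheme of \cite{Wei,PSS}. Let $x_0=0$, $e=e_1$ and $P=P_e$, and let $\Sigma_r$ be the spherical part of $\partial Q_r$.

\step{Step 1. Blowups are homogeneous.} Put
\[
W(r)=r^{-n}\Big(\int_{Q_r}|\nabla u|^2dm+2\int_{B_r}\chi\Big)-s\,r^{-n-1}\int_{\Sigma_r}y^{1-2s}u^2.
\]
Since $u=0$ on $\supp\mu$, \eqref{weak} gives $\int_{Q_r}|\nabla u|^2dm=\int_{\Sigma_r}y^{1-2s}uu_r$ for a.e.\ $r$. Together with \eqref{inner} for radial fields, this yields the Weiss formula
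\[
W'(r)=2r^{-n-2}\int_{\Sigma_r}y^{1-2s}(X\cdot\nabla u-su)^2.
\]
As $|u|\le C|X|^s$, the function $W$ is bounded below, so $W'$ is integrable near $0$.

By Lemma~\ref{l:comp}, any sequence of pairs $(r^{-s}u(rX),\chi(rx))$ with $r\to0$ has a subsequence converging to a stationary pair $(u_0,\chi_0)$ in the half-space. The integrability of $W'$ shows that $u_0$ is homogeneous of degree $s$. By strong convergence, $\chi_0\in\{0,M\}$ and $\chi_0=M$ on $\{u_0>0\}$, almost everywhere. The measure of the pair is supported in $\{u_0=0\}$.

\step{Step 2. The blowup is a multiple of $P$.} By the hypotheses, $u_0\le0$ on $\{x_1\le0,\ y=0\}$ and $(u_0)_+\not\equiv0$. Test \eqref{weak} with $(u_0)_+$ times a radial cutoff. By homogeneity, the weighted Rayleigh quotient of $(u_0)_+$ on $\Sigma_1$ equals $s(n-s)$.

This number is the first eigenvalue for functions vanishing on $\{x_1\le0,\ y=0\}$, since $P$ is a positive eigenfunction with that eigenvalue. The first eigenvalue is simple, so $(u_0)_+=\alpha P$ with $\alpha>0$. Since $P>0$ for $y>0$, we get $u_0=\alpha P$.

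\step{Step 3. The coefficient.} Write $x_1=r\cos\vartheta$ and $y=r\sin\vartheta$. Then
\[
P=r^s\cos^{2s}(\vartheta/2),\qquad\partial_1P=\partial_rP=\frac{sP}r,\qquad|\nabla P|=\frac{sP}{r\cos(\vartheta/2)}.
\]
The field $y^{1-2s}\big(\partial_1P\,\nabla P-\frac12|\nabla P|^2e_1\big)$ is divergence free and has no flux through $\{y=0,\ x_1\ne0\}$. Its outward flux through a half-circle $r=\mathrm{const}$ is
\[
c_*=4^{-s}s^2\int_0^\pi\tan^{1-2s}(\vartheta/2)\,d\vartheta=\frac{\pi s^2}{4^s\sin\pi s}.
\]
Hence \eqref{inner} with $\xi=\zeta e_1$ becomes
\[
c_*\alpha^2\int_{\{x_1=y=0\}}\zeta+\int_{\R^n}\chi_0\,\partial_1\zeta=0.
\]
Since $\chi_0=M$ for $x_1>0$, it follows that $\chi_0=M-c_*\alpha^2$ for $x_1<0$. But $\chi_0\in\{0,M\}$ and $\alpha>0$, so $\alpha^2=M/c_*$. All blowups therefore coincide, which is the assertion.
\end{proof}

\begin{remark}
For $u_\eps\ge0$, part (ii) corresponds to \cite[Theorem~4.1]{PSS}. Two points differ from the arXiv version of that paper. First, strong convergence of $\B_\eps(u_\eps)$ is inferred there from weak-$*$ convergence, and Lemma~\ref{l:comp} supplies an argument for this step. Second, Step~3 gives the value $2c_*$ for the constant denoted there by $c_0(s)$. For $s=1/2$ this is $\pi/4$ rather than $\pi/8$.
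\end{remark}

\appendix
\section{}

We prove the two inequalities used in \S\ref{s:limit}. The constants depend only on $n,s,p,\lambda,\Lambda$.

\begin{lemma}\label{l:fk}
Every $\zeta\in\X$ satisfies
\[
\|\zeta\|_{L^p}\le C\,|\{\zeta\ne0\}|^{s/n}\,[\zeta].
\]
A sequence in $\X$ with bounded $[\zeta]$ and supports in a fixed ball is precompact in $L^p$.
\end{lemma}

\begin{proof}
By \eqref{nu}, there is $\delta>0$ such that the restriction $\nu_0$ of $\nu$ to $B_1\setminus B_\delta$ satisfies $\int|e\cdot h|^pd\nu_0\ge\lambda/2$ for all unit vectors $e$. Its mass is at most $C$. The operator $A\zeta=\int D_h\zeta\,d\nu_0(h)$ therefore satisfies $\|A\zeta\|_{L^p}\le C[\zeta]$. Its Fourier multiplier $\int(1-\cos\xi\cdot h)\,d\nu_0$ has bounded derivatives of every order, and it is at least $c$ for $1/2\le|\xi|\le2$.

Let $\hat\eta\in C_c^\infty(B_1)$ equal $1$ in $B_{1/2}$, and put $\eta_r=r^{-n}\eta(\cdot/r)$. The Fourier transform of $\eta_{1/2}-\eta_1$ is supported in the annulus above. Dividing it by the multiplier, we get $(\eta_{1/2}-\eta_1)*\zeta=k*A\zeta$ with $\|k\|_{L^1}\le C$. By scaling, $\|(\eta_{r/2}-\eta_r)*\zeta\|_{L^p}\le Cr^s[\zeta]$ for all $r>0$. Summing over dyadic scales,
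\[
\|\zeta-\eta_r*\zeta\|_{L^p}\le Cr^s[\zeta].
\]
Let $V=|\{\zeta\ne0\}|$. Since $\|\eta_r*\zeta\|_{L^\infty}\le Cr^{-n/p}\|\zeta\|_{L^p}$, we obtain
\[
\|\zeta\|_{L^p}\le Cr^s[\zeta]+C(Vr^{-n})^{1/p}\|\zeta\|_{L^p}.
\]
Choosing $r$ to be a large multiple of $V^{1/n}$ gives the inequality. Compactness follows from the bound on $\zeta-\eta_r*\zeta$ and the equicontinuity of $\eta_r*\zeta$ for fixed $r$.
\end{proof}

\begin{lemma}[De Giorgi--Stampacchia]\label{l:stamp}
Let $z\in\X$ satisfy $[(z-k)_+]^p\le A\,|\{z>k\}|$ for all $k\ge0$. Then, for all $k\ge0$,
\[
z\le k+CA^{1/p}|\{z>k\}|^{s/n}\quad\text{a.e.}
\]
\end{lemma}

\begin{proof}
For $d>0$ put $k_i=k+d(1-2^{-i})$ and $V_i=|\{z>k_i\}|$. Chebyshev's inequality and Lemma~\ref{l:fk}, applied to $(z-k_i)_+$, give
\[
V_{i+1}\le C\,2^{ip}d^{-p}A\,V_i^{1+sp/n}.
\]
If $d^p\ge C'AV_0^{sp/n}$ with $C'$ large, then $V_i\le2^{-in/s}V_0$ by induction. Hence $z\le k+d$ a.e.
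\end{proof}

\begin{thebibliography}{ADEJ}
\bibitem[ADEJ]{ADEJ} N. Alibaud, F. del Teso, J. Endal, E. R. Jakobsen, \emph{The Liouville theorem and linear operators satisfying the maximum principle}, J. Math. Pures Appl. 142 (2020).
\bibitem[All]{All} M. Allen, \emph{Separation of a lower dimensional free boundary in a two-phase problem}, Math. Res. Lett. 19 (2012).
\bibitem[AP]{AP} M. Allen, A. Petrosyan, \emph{A two-phase problem with a lower-dimensional free boundary}, Interfaces Free Bound. 14 (2012).
\bibitem[AS]{AS} M. Allen, M. Smit Vega Garcia, \emph{Two-phase almost minimizers for a fractional free boundary problem}, arXiv:2308.06357.
\bibitem[BCN]{BCN} H. Berestycki, L. A. Caffarelli, L. Nirenberg, \emph{Uniform estimates for regularization of free boundary problems}, in Analysis and Partial Differential Equations, Dekker, 1990.
\bibitem[BN]{BN} H. Berestycki, L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991).
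\bibitem[BLS]{BLS} L. Brasco, E. Lindgren, A. Schikorra, \emph{Higher H\"older regularity for the fractional $p$-Laplacian in the superquadratic case}, Adv. Math. 338 (2018).
\bibitem[CSi]{CSi} X. Cabr\'e, Y. Sire, \emph{Nonlinear equations for fractional Laplacians, I}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014).
\bibitem[CSM]{CSM} X. Cabr\'e, J. Sol\`a-Morales, \emph{Layer solutions in a half-space for boundary reactions}, Comm. Pure Appl. Math. 58 (2005).
\bibitem[Caf]{Caf} L. A. Caffarelli, \emph{Uniform Lipschitz regularity of a singular perturbation problem}, Differential Integral Equations 8 (1995).
\bibitem[CLW]{CLW} L. A. Caffarelli, C. Lederman, N. Wolanski, \emph{Uniform estimates and limits for a two phase parabolic singular perturbation problem}, Indiana Univ. Math. J. 46 (1997).
\bibitem[CRS]{CRS} L. A. Caffarelli, J.-M. Roquejoffre, Y. Sire, \emph{Variational problems for free boundaries for the fractional Laplacian}, J. Eur. Math. Soc. 12 (2010).
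\bibitem[CSS]{CSS} L. A. Caffarelli, S. Salsa, L. Silvestre, \emph{Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian}, Invent. Math. 171 (2008).
\bibitem[CS]{CS} L. A. Caffarelli, L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007).
\bibitem[CM]{CM} R. Costa, D. Marcon, \emph{Bernoulli problem for the fractional $p$-Laplacian}, arXiv:2607.16444.
\bibitem[DM]{DM} G. Dal Maso, \emph{An Introduction to $\Gamma$-Convergence}, Birkh\"auser, 1993.
\bibitem[dPT]{dPT} D. dos Prazeres, E. Topp, \emph{Interior regularity results for fractional elliptic equations that degenerate with the gradient}, arXiv:2004.02936.
\bibitem[Ev]{Ev} L. C. Evans, \emph{The perturbed test function method for viscosity solutions of nonlinear PDE}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989).
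\bibitem[FKS]{FKS} E. B. Fabes, C. E. Kenig, R. P. Serapioni, \emph{The local regularity of solutions of degenerate elliptic equations}, Comm. Partial Differential Equations 7 (1982).
\bibitem[FR]{FR} X. Fern\'andez-Real, X. Ros-Oton, \emph{Integro-Differential Elliptic Equations}, Birkh\"auser, 2024.
\bibitem[IS]{IS} C. Imbert, L. Silvestre, \emph{Estimates on elliptic equations that hold only where the gradient is large}, J. Eur. Math. Soc. 18 (2016).
\bibitem[IL]{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).
\bibitem[Mod]{Mod} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem[Mos]{Mos} J. Moser, \emph{Minimal solutions of variational problems on a torus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 3 (1986).
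\bibitem[NST]{NST} T. M. Nascimento, A. Sobral, E. V. Teixeira, \emph{Uniform Lipschitz regularity for two-phase singularly perturbed fully nonlinear elliptic equations}, arXiv:2608.16653.
\bibitem[PSS]{PSS} A. Petrosyan, W. Shi, Y. Sire, \emph{Singular perturbation problem in boundary/fractional combustion}, arXiv:1508.04583.
\bibitem[RW]{RW} X. Ros-Oton, M. Weidner, \emph{Optimal regularity for nonlocal elliptic equations and free boundary problems}, arXiv:2403.07793.
\bibitem[ST]{ST} S. Snelson, E. V. Teixeira, \emph{Regularity and nondegeneracy for nonlocal Bernoulli problems with variable kernels}, arXiv:2403.11937.
\bibitem[Wei]{Wei} G. S. Weiss, \emph{A singular limit arising in combustion theory: fine properties of the free boundary}, Calc. Var. Partial Differential Equations 17 (2003).
\bibitem[Yan]{Yang} R. Yang, \emph{Optimal regularity and nondegeneracy of a free boundary problem related to the fractional Laplacian}, Arch. Ration. Mech. Anal. 208 (2013).
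\end{thebibliography}

\end{document}
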